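\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1.2in,bottom=1.2in,left=1in,right=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\TL}{TL}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\renewcommand{\le}{\leqslant}
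\renewcommand{\ge}{\geqslant}
\renewcommand{\tilde}{\widetilde}

\title[Irreducible representations of the mapping class group]{Irreducible representations of the mapping class group of dimension at most $(3^g+1)/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $g\ge 450$, every irreducible complex representation of a genus $g$ mapping class group of dimension less than $(3^g-1)/2$ comes from an algebraic representation of $\Sp(2g,\C)$. The bound is optimal: the first exceptions are exactly the four Weil representations of $\Sp(2g,\F_3)$. For every $g\ge 3$ the same conclusion holds below dimension $2^g-1$. Any number of punctures and boundary components is allowed. As a corollary, a faithful representation must have dimension exponential in $g$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected oriented surface of genus $g\ge3$ with finitely many punctures and boundary components (possibly none), and let $\Mod(S)$ be its pure mapping class group. Let $H$ be the first complex homology of the closed surface obtained by filling in the punctures and boundary components. The action on $H$ gives a surjection
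\[
\Psi:\Mod(S)\to\Sp(2g,\Z),
\]
whose kernel we denote by $\cI(S)$. All representations in this paper are complex and finite-dimensional.

Two families of irreducible representations factor through $\Psi$. The \emph{algebraic} ones are the pullbacks of the irreducible representations $V_\lambda$ of $\Sp(2g,\C)$, indexed by partitions $\lambda$ with at most $g$ parts. The \emph{Weil representations} are the pullbacks of the four Weil representations of $\Sp(2g,\F_3)$. Two of these have dimension $(3^g-1)/2$ and two have dimension $(3^g+1)/2$. Our main result is that in large genus nothing else appears until after the Weil representations.

\begin{maintheorem}\label{thm:A}
Let $g\ge450$. Every irreducible representation of $\Mod(S)$ of dimension less than $5(3^{g-2}-1)$ is algebraic or is one of the four Weil representations. In particular, the least dimension of a non-algebraic irreducible representation is exactly $(3^g-1)/2$.
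\end{maintheorem}

A smaller exponential range holds in every genus. It is optimal for $g=3$, because $\Sp(6,\F_2)$ has an irreducible representation of dimension $7$.

\begin{maintheorem}\label{thm:B}
Let $g\ge3$. Every irreducible representation of $\Mod(S)$ of dimension less than $2^g-1$ is algebraic.
\end{maintheorem}

Both theorems rest on the following criterion, which has no hypothesis on the dimension.

\begin{maintheorem}\label{thm:C}
Let $g\ge 3$, and let $a_1,\dots,a_{g-2}\subset S$ be disjoint simple closed curves with connected complement. An irreducible representation of $\Mod(S)$ that is annihilated by $(T_{a_1}-1)\cdots(T_{a_{g-2}}-1)$ is algebraic.
\end{maintheorem}

Franks--Handel \cite{FH} and Korkmaz \cite{Kor} treated dimensions up to $2g$, and Kasahara \cite{Kas} treated dimension $2g+1$. For surfaces with at most one puncture or boundary component, Kaufmann--Salter--Zhang--Zhong \cite{KSZZ} classified all representations up to dimension $3g-3$, and Brevidelli \cite{Bre} reached $4g-4$. The closest work to ours is that of Kim--Wan \cite{KW}, for the same surfaces. They prove that for $g\ge4$ the next irreducible representation after $H$ has dimension $2g^2-g-1$. They also prove that an irreducible representation whose dimension is bounded by a fixed polynomial in $g$ factors through $\Psi$ once $g$ is large, and that the dimension of a faithful representation grows faster than any polynomial. Theorems \ref{thm:A} and \ref{thm:B} replace these polynomial ranges by exponential ones. They have the following consequence for reducible representations.

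\begin{maincor}\label{cor:D}
Let $V$ be a representation of $\Mod(S)$ of dimension $n$.
\begin{enumerate}
\item If $n<2^g-1$, or if $g\ge450$ and $n<5(3^{g-2}-1)$, then $\cI(S)$ acts unipotently. In particular $V$ is not faithful.
\item If $n<2^g-1$, or if $g\ge450$ and $n<(3^g-1)/2$, then every composition factor of $V$ is algebraic. In particular $V$ is trivial if it is unitary.
\end{enumerate}
\end{maincor}

\para{Idea of proof}
To prove Theorem \ref{thm:C}, we take the last nonzero product of operators $T_{a_i}-1$ and look in its image for a vector fixed by $\cI(S)$. This strategy is due to Kim--Wan \cite[Section 5]{KW}, who carry it out by cutting curves into arcs. Products of two such operators were studied earlier by Brevidelli \cite{Bre}. Our implementation is different. The vector defines a function of $k$ disjoint curves, and we take $k$ minimal among all functions of this kind. Each obstruction to Torelli invariance is then a function of fewer curves, and so vanishes. Since the Torelli group is generated on three handles at a time, only three curves ever move, and three spare handles suffice.

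It remains to show that a representation failing the criterion is large. We remove one handle at a time and count composition factors. Four factors at each step give growth $4^g$. If there are at most three, Proposition \ref{prop:short} shows that Dehn twists satisfy the Temperley--Lieb relations; this generalizes the computation with transvections in \cite[Section 6]{KSZZ}. The chain and lantern relations then restrict the Temperley--Lieb parameters so severely that the only slow growth left is $3^g$, at a cube root of unity. The link between these parameters and Weil representations goes back to Goldschmidt--Jones \cite{GJ}. Counting nontrivial handles, and inducting on representations with a nontrivial boundary twist, are devices from \cite[Section 2]{KW}.

\para{Interpretation in terms of local systems}
Each $V_\lambda$ occurs in the cohomology of a fiber power of the universal curve, and the Weil representations have finite monodromy. So in the ranges of Theorems \ref{thm:A} and \ref{thm:B}, every semisimple local system on $\mathcal M_{g,n}$ is of geometric origin (compare \cite{Litt}). Corollary \ref{cor:D}(2) says that in its range, every local system is a rational representation of the completion of $\Mod(S)$ relative to $\Sp(2g,\C)$, the proalgebraic group studied by Hain \cite{Hain}.

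\para{Beyond Theorem \ref{thm:A}}
We do not obtain the optimal range of genera. The number $450$ comes from crude starting values in two recursions. Some restriction is needed, since $\Sp(6,\F_2)$ and $\Sp(8,\F_2)$ have irreducible representations of dimensions $7$ and $35$.

\begin{question}
Does Theorem \ref{thm:A} hold for all $g\ge5$?
\end{question}

Nor do we claim that a new representation appears in dimension $5(3^{g-2}-1)$. The second kind of parameters in Lemma \ref{lem:param} suggests the following.

\begin{question}
For $S$ not closed and $g$ large, is $3^g$ the least dimension of an irreducible representation that does not factor through $\Psi$?
\end{question}

\section{A recollection of prior results}

\subsection{Conventions and generators}
The group $\Mod(S)$ is a quotient of the mapping class group of a compact surface of the same genus with nonempty boundary. From now on we therefore assume that $S$ is such a surface. We write $\Sigma_{h,r}$ for the surface of genus $h$ with $r$ boundary components, and $R\setminus c$ for the surface $R$ cut along $c$. Curves are simple, closed, and taken up to isotopy. A \emph{$k$-system} is a $k$-tuple of disjoint curves with connected complement. We use without comment the change-of-coordinates principle, the chain and lantern relations, the Birman exact sequence, and the perfectness of $\Mod(R)$ in genus at least $3$; see \cite{FM}.

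A \emph{handle} is a subsurface $A\cong\Sigma_{1,1}$. Its group $\Gamma_A\cong B_3$ is generated by $T_a,T_b$ for any two curves $a,b\subset A$ meeting once. The \emph{flip} $\phi=(T_aT_b)^3$ is central in $\Gamma_A$, acts by $-1$ on $H_1(A)$, and satisfies $\phi^2=T_{\partial A}$.

\begin{theorem}[{\cite[Proposition 2.10 and Theorem 3.1]{LP}; see also \cite[Section 4.4]{FM}}]\label{thm:gen}
For $h\ge2$ and $r\ge1$, the group $\Mod(\Sigma_{h,r})$ is generated by the twists about $2h+r$ nonseparating curves: a chain $x_1,\dots,x_{2h}$, a curve $x_0$ meeting $x_4$ once, and $r-1$ curves each meeting $x_2$ once. There are no other intersections.
\end{theorem}

In particular, if $R$ has genus at least $2$ and $a,b$ meet once, then $\Mod(R\setminus a)$ and $T_b$ generate $\Mod(R)$.

Let $a,b,a'$ be a chain whose regular neighborhood $N\cong \Sigma_{1,2}$ has boundary $y\cup y'$. Put $\phi=(T_aT_b)^3=T_a^2T_bT_a^2T_b$. In the braid group, $(T_aT_bT_{a'})^4=\phi\, T_{a'}T_bT_a^2T_bT_{a'}$, so the chain relation reads
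\begin{equation}\label{eq:chain}
T_yT_{y'}=(\phi T_{a'})^2\,T_a^{-2}.
\end{equation}
Suppose that $\phi$ acts by a scalar $s$ on a $\Mod(N)$-module. Then so does its conjugate $(T_{a'}T_b)^3$. Applying \eqref{eq:chain} to the chain in both orders gives
\begin{equation}\label{eq:scalar}
T_yT_{y'}=s^2\,T_{a'}^2T_a^{-2}\qquad\text{and}\qquad T_a^4=T_{a'}^4 .
\end{equation}

\subsection{The work of Korkmaz and Kim--Wan}

\begin{lemma}[cf.\ {\cite[Lemma 4.3]{Kor}}]\label{lem:inv}
Let $R$ have genus at least $3$, let $V$ be a $\Mod(R)$-module, and let $a,b$ be curves that meet once or form a $2$-system.
\begin{enumerate}
\item If $T_a=T_b$ on $V$ (for instance, if $T_a$ is scalar), then $V$ is trivial.
\item Let $E_c$ denote the kernel of a fixed polynomial in $T_c$, or let it denote the image. If $E_a=E_b$, then $E_a$ is a submodule.
\end{enumerate}
\end{lemma}
\begin{proof}
By conjugation, the equality holds for all pairs of the same topological type. Two curves meeting once form $2$-systems with a common third curve, so in either case it holds for all pairs meeting once. Hence the generators of Theorem \ref{thm:gen} all act in the same way in (1), and all preserve $E_a$ in (2). In (1), perfectness finishes the proof.
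\end{proof}

Call a representation \emph{unipotent} if nonseparating twists act unipotently. The next two results are needed only for Theorem \ref{thm:B}.

\begin{theorem}[{\cite[Theorems 1 and 2]{Kor}}]\label{thm:kor}
A representation of $\Mod(S)$ of dimension at most $2g$ is trivial or isomorphic to $H$.
\end{theorem}

\begin{lemma}[{\cite[Lemma 2.2]{KW}}]\label{lem:KW}
A representation of $\Mod(S)$ of dimension less than $2^g-1$ is unipotent.
\end{lemma}

\subsection{The Torelli group}
For $g\ge3$, the Torelli group of the closed surface is generated by the maps $T_yT_{y'}^{-1}$ for which $y,y'$ are nonseparating and bound a copy of $\Sigma_{1,2}$ (Johnson \cite{Joh}). We also need the following.

\begin{theorem}[{Church--Putman \cite[Proposition 4.5]{CP}}]\label{thm:CP}
Let $A_1,\dots,A_g\subset\Sigma_{g,1}$ be disjoint handles, $g\ge3$. For $J\subset\{1,\dots,g\}$ with $|J|=3$ there are subsurfaces $\Sigma_J\cong\Sigma_{3,1}$, containing $A_i$ for $i\in J$ and missing the other $A_i$, such that the groups $\cI(\Sigma_J)$ generate $\cI(\Sigma_{g,1})$.
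\end{theorem}

\begin{lemma}\label{lem:path}
Let $m\ge1$, let $R$ have genus at least $3m$, and let $\bar R$ be the closed surface obtained by capping its boundary. Any two oriented nonseparating curves in $R$ that are homologous in $\bar R$ are joined by a sequence of such curves, in which consecutive terms are disjoint and cut $R$ into two pieces of genus at least $m$.
\end{lemma}
\begin{proof}
For closed surfaces, and without the condition on the pieces, this is Putman's theorem that the complex of homologous curves is connected in genus at least $3$ \cite{Put}. Regard the boundary components of $R$ as marked points of $\bar R$. A generic isotopy in $\bar R$ crosses them finitely often, and each crossing replaces a curve by a disjoint one. So paths lift to $R$. If two consecutive curves cut off a piece of genus less than $m$, insert a curve in the other piece that cuts off genus exactly $m$ with one of them. Both new steps satisfy the condition.
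\end{proof}

\subsection{The symplectic group}\label{sec:sp}
By superrigidity \cite{BMS,Mar}, a representation of $\Sp(2g,\Z)$ agrees on a finite-index subgroup with an algebraic representation. A unipotent matrix is determined by any of its positive powers, and transvections generate. Hence \emph{an irreducible unipotent representation that factors through $\Psi$ is algebraic}.

The quotient of $\Sp(2g,\Z)$ by the cubes of transvections is $\Sp(2g,\F_3)$ (Mennicke \cite{Men}). The only nontrivial irreducible representations of this group of dimension less than $(3^g-1)(3^g-3)/8$ are the four Weil representations (Tiep--Zalesskii \cite[Theorem 5.2]{TZ}).

For $0\le k\le n$, the representation $V_{(1^k)}$ of $\Sp(2n,\C)$ has dimension
\[
d(n,k)=\binom{2n}{k}-\binom{2n}{k-2}=\binom{2n+1}{k}-\binom{2n+1}{k-1}=\frac{n+1-k}{n+1}\binom{2n+2}{k}.
\]

\begin{lemma}\label{lem:num}
\begin{enumerate}
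\item If $|\lambda|=k\le n$, then the representation $V_\lambda$ of $\Sp(2n,\C)$ has dimension at least $d(n,k)$.
\item We have $d(n,k)\ge3^{n+1}$ if $n\ge63$ and $n-15\le k\le n$, and also if $n=16$ and $14\le k\le16$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By King \cite{King}, $\dim V_\lambda$ counts the semistandard tableaux of shape $\lambda$ in the alphabet $1<\bar1<\dots<n<\bar n$ whose entries in row $i$ are at least $i$. Writing the entries of such a tableau of shape $(1^k)$ into $\lambda$, row by row, gives one of shape $\lambda$. This map is injective.

(2) Put $m=n+1\ge64$. Each of the first $16$ steps away from $\binom{2m}{m}\ge4^m/(2\sqrt m)$ loses at most a factor of $2$. So $d(n,k)\ge4^m/(2^{17}m^{3/2})$, which exceeds $3^m$ because $(4/3)^{64}>2^{26}$. For $n=16$, the smallest of the three values is $d(16,16)=129644790>3^{17}$.
\end{proof}

\section{A criterion to be algebraic}

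In this section we prove Theorem \ref{thm:C}. Fix disjoint handles $A_1,\dots,A_g\subset S$, with groups $\Gamma_i$ and flips $\phi_i$, and oriented curves $a_i,b_i\subset A_i$ meeting once. Write $N_c=T_c-1$. Systems in this section are oriented.

\subsection{Forms}

\begin{definition}
A \emph{$k$-form} in a $\Mod(S)$-module $V$ is a vector $u$ such that
\begin{enumerate}
\item $u$ is fixed by $\Mod(S\setminus(a_1\cup\dots\cup a_k))$, and
\item for each $i\le k$, some $\Gamma_i$-equivariant linear map $H_1(A_i;\C)\to V$ sends $[a_i]$ to $u$.
\end{enumerate}
Thus a $0$-form is an invariant vector.
\end{definition}

Condition (1) says that there is an equivariant function $\Phi$ on $k$-systems with $\Phi(a_1,\dots,a_k)=u$. Condition (2) says that when one curve varies in a handle disjoint from the others, $\Phi$ is linear in its homology class in that handle. We also call $\Phi$ a $k$-form. Permuting its arguments gives another $k$-form. A $1$-form satisfies
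\begin{equation}\label{eq:skein}
T_b\Phi(x)=\Phi(x)+\pair{b,x}\Phi(b)\qquad\text{whenever } i(b,x)\le1,
\end{equation}
where signs are chosen so that $T_b[x]=[x]+\pair{b,x}[b]$.

\begin{lemma}\label{lem:exist}
If $V\ne0$ is annihilated by $N_{a_1}\cdots N_{a_{g-2}}$, then $V$ is unipotent and contains a nonzero $k$-form for some $k\le g-3$.
\end{lemma}
\begin{proof}
Let $d\le g-3$ be maximal with $U=N_{a_1}\cdots N_{a_d}V\ne0$. Every nonseparating twist of $S\setminus(a_1\cup\dots\cup a_d)$ acts trivially on $U$. So the whole mapping class group of this surface acts trivially, including the twists $T_{a_i}$. If $T_{a_1}$ had an eigenspace $E$ with eigenvalue different from $1$, the same argument would show that $T_{a_1}$ acts trivially on the last nonzero space $N_{a_1}\cdots N_{a_j}E$. So $V$ is unipotent.

The commuting flips $\phi_1,\dots,\phi_d$ preserve $U$. Let $u\in U$ be a joint eigenvector. Fix $i\le d$ and put $e=N_{a_i}$, $f=N_{b_i}$. On the $\Gamma_i$-module $\prod_{j\le d,\,j\ne i}N_{a_j}V$ we have $e^2=0$, and hence $f^2=0$. The braid relation becomes $efe+e=fef+f$. Since $eu=0$, the vector $w=u+efu$ is killed by $e$ and $f$. The vector $u'=u-w$ satisfies $eu'=0$ and $efu'=-u'$, so it is the image of $[a_i]$ under an equivariant map from $H_1(A_i;\C)$. Now $\phi_i$ fixes $w$ and negates $u'$, so $u=w$ or $u=u'$.

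Renumber so that $u=u'$ exactly for $i\le k$. Then $u$ is also fixed by $T_{b_i}$ for $k<i\le d$. By the consequence of Theorem \ref{thm:gen} noted above, $u$ is a $k$-form.
\end{proof}

Let $UTR$ be the unit tangent bundle of $R=\Sigma_{h,r}$. The space $H_1(UTR;\C)$ has dimension $2h+r$. It contains the fiber class $z$ and the tangent lift $\tilde x$ of each oriented curve $x$. The map $x\mapsto\tilde x$ is a $1$-form, since a handle has a framing in which all its nonseparating curves have winding number zero (compare \cite{Trapp}). The lifts of the boundary curves of a pair of pants sum to $\pm z$. So the lifts of nonseparating curves span $H_1(UTR;\C)$ when $h\ge2$, and span it modulo $z$ when $h=1$. The following lemma is contained in \cite[Lemma 2.6]{KW} for $h\ge3$.

\begin{lemma}\label{lem:UT}
Let $h\ge2$. Every $1$-form $\Phi$ in a $\Mod(R)$-module $V$ is given by $\Phi(x)=L(\tilde x)$ for a unique equivariant linear map $L:H_1(UTR;\C)\to V$.
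\end{lemma}
\begin{proof}
By \eqref{eq:skein}, the lifts of the $2h+r$ curves of Theorem \ref{thm:gen} span a submodule. It contains the lifts of all nonseparating curves, so these $2h+r$ lifts form a basis. Define $L$ on this basis. It is equivariant by \eqref{eq:skein}, so $\Phi(x)=L(\tilde x)$ for every $x$.
\end{proof}

\subsection{Minimal forms are homological}
For the next three lemmas, let $\Phi$ be a nonzero $k$-form in $V$ with $1\le k\le g-3$, and assume that \emph{$V$ contains no nonzero $j$-form with $j<k$}. Square brackets denote classes in $H$. For a system $s$, we write $s^\perp\subset H$ for the orthogonal complement of its classes.

\begin{lemma}[One curve]\label{lem:one}
For each $(k-1)$-system $s$, the function $x\mapsto\Phi(s,x)$ is the restriction of a linear function of $[x]\in s^\perp$.
\end{lemma}
\begin{proof}
We may take $s=(a_1,\dots,a_{k-1})$. Let $R=S\setminus s$, and let $R'\subset R$ be the complement of $A_1,\dots,A_{k-1}$. By Lemma \ref{lem:UT}, $\Phi(s,x)=L(\tilde x)$. The map $H_1(UTR;\C)\to H$ has image $s^\perp$. Its kernel is spanned by $z$ and the lifts of the boundary components of $R'$.

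Let $w$ lie in this kernel. Then $w$ is a combination of $z$ and lifts of boundary components of $R$, so $\Mod(R)$ fixes $L(w)$. Also, $w$ comes from $H_1(UTR';\C)$, so $L(w)$ is a combination of vectors $\Phi(s,x)$ with $x\subset R'$. Each of these satisfies condition (2) for $A_1,\dots,A_{k-1}$. So $L(w)$ is a $(k-1)$-form, and therefore vanishes.
\end{proof}

\begin{lemma}[Two curves]\label{lem:two}
For each $(k-2)$-system $s$, the vector $\Phi(s,x,y)$ depends only on $[x]$ and $[y]$.
\end{lemma}
\begin{proof}
The surface $R=S\setminus s$ has genus at least $5$. By Lemma \ref{lem:one}, we have $\Phi(s,x,y)=F_x([y])$ for a linear map $F_x$ on $(s,x)^\perp$. We must show that $F_x$ depends only on $[x]$.

Let $\sigma$ lie in the span of the classes $[s_j]$. Let $\Lambda_\sigma(y)$ be the value at $\sigma$ of the linear function $[x]\mapsto\Phi(s,x,y)$. Then $\Lambda_\sigma$ is a $1$-form on $R$. Indeed, it is equivariant, and when $y$ varies in a handle we can write $\sigma$ as a combination of classes of nonseparating curves in the complement of that handle. By Lemma \ref{lem:UT}, we may regard $\Lambda_\sigma$ as a linear map on $H_1(UTR;\C)$.

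Suppose that $x,x'$ are homologous in $\bar R$ and cut $R$ into two pieces of positive genus. Then $\sigma=[x']-[x]$ lies in the span of the $[s_j]$. For every nonseparating curve $y$ of either piece,
\begin{equation}\label{eq:diff}
\Lambda_\sigma(\tilde y)=(F_{x'}-F_x)([y]).
\end{equation}
First choose $x,x'$ so that both pieces have genus at least $2$ and $\sigma=\pm[s_j]$. The lifts $\tilde y$ then span a subspace containing $z$ and the lifts of all boundary components of $R$. This subspace contains the kernel of $H_1(UTR;\C)\to H$, so $\Lambda_\sigma$ kills that kernel by \eqref{eq:diff}. By linearity in $\sigma$, every $\Lambda_\sigma$ descends to $s^\perp$.

For general $x,x'$ as above, the classes $[y]$ span $(s,x)^\perp=(s,x')^\perp$. So \eqref{eq:diff} gives $F_{x'}-F_x=\Lambda_{[x']-[x]}$ on this space. Summing along a path from Lemma \ref{lem:path}, we get the same formula for any $x,x'$ that are homologous in $\bar R$. In particular $F_{x'}=F_x$ when $[x']=[x]$.
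\end{proof}

\begin{lemma}[Three curves]\label{lem:three}
Let $s$ be a $(k-3)$-system, and let $\Sigma\cong\Sigma_{h,1}$ be a subsurface of $S\setminus s$, where $h=g-k+3$. If $(c,x,y)$ and $(c',x',y')$ are systems in $\Sigma$ with the same homology classes, then $\Phi(s,c',x',y')-\Phi(s,c,x,y)$ is fixed by $\Mod(\Sigma)$.
\end{lemma}
\begin{proof}
Call a tuple in $H_1(\Sigma;\Z)$ a \emph{frame} if it is a basis of an isotropic direct summand. If $([c],\xi,\eta)$ is a frame, then $\xi,\eta$ are represented by curves $x,y$ that extend $c$ to a system. By Lemma \ref{lem:two} we may define $F_c(\xi,\eta)=\Phi(s,c,x,y)$. We must show that $D=F_{c'}-F_c$ takes $\Mod(\Sigma)$-invariant values. By Lemma \ref{lem:one}, $D(\xi,\cdot)$ extends linearly to $\pair{[c],\xi}^\perp$, and likewise in the other variable.

Since $h\ge6$, Lemma \ref{lem:path} lets us assume that $c,c'$ cut $\Sigma$ into pieces $P_1,P_2$ of genus at least $2$, with $\partial\Sigma\subset P_2$. Let $L_i$ be the image of $H_1(P_i;\Z)$. These subgroups are orthogonal, their sum is $[c]^\perp$, and their intersection is $\Z[c]$.

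\smallskip\noindent\emph{Step 1: $D(\xi,\eta)=0$ if one of $\xi,\eta$ lies in $L_1\cup L_2$.}
If both do, we can choose $x,y$ disjoint from $c\cup c'$, and Lemma \ref{lem:one} applies. Suppose only that $\xi\in L_1\cup L_2$. Because both pieces have genus at least $2$, the vectors $\eta\in L_1\cup L_2$ that complete $([c],\xi)$ to a frame span $\pair{[c],\xi}^\perp$. So $D(\xi,\cdot)=0$. The other case is symmetric.

\smallskip\noindent\emph{Step 2: reduction to one vector.}
Any other $\xi$ can be written as $\xi=m_1p_1+m_2p_2$, where $m_1,m_2$ are nonzero coprime integers and $p_i\in L_i$ is primitive modulo $[c]$. After changing coordinates, we may assume the following about the generators $x_0,\dots,x_{2h}$ of Theorem \ref{thm:gen} for $\Sigma$. The piece $P_1$ is a regular neighborhood of $x_1\cup\dots\cup x_{2j+1}$ containing $x_0$, where $2\le j\le h-3$. The curves $x_i$ with $i>2j+2$ lie in $P_2$. Finally, $p_1=[x_1]$ and $p_2=[x_{2h}]$. Put $q_1=\pm[x_2]$ and $q_2=\pm[x_{2h-1}]$, with $\pair{p_i,q_i}=1$. Let
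\[
\eta=m_2q_1-m_1q_2,\qquad v=D(\xi,\eta);
\]
note that $([c],\xi,\eta)$ is a frame. The vectors of $L_1\cap p_1^\perp$ and $L_2\cap p_2^\perp$ that complete $([c],\xi)$ to a frame span $\pair{[c],p_1,p_2}^\perp$. By Step 1, $D(\xi,\cdot)$ vanishes on this subspace. It is a hyperplane in $\pair{[c],\xi}^\perp$ and does not contain $\eta$, so all values of $D(\xi,\cdot)$ are multiples of $v$. Symmetrically, $D(\cdot,\eta)$ vanishes on $\pair{[c],q_1,q_2}^\perp$.

\smallskip\noindent\emph{Step 3: each generator fixes $v$.}
Let $w$ be a generating curve in $P_i$. Then $T_wv=D(T_w\xi,T_w\eta)$. If $\pair{w,p_i}=0$, then $T_w$ fixes $\xi$ and changes $\eta$ by a multiple of $[w]\in\pair{[c],p_1,p_2}^\perp$, so $T_wv=v$. Otherwise $[w]=\pm q_i$, and the symmetric argument applies.

The one remaining generator is $w=x_{2j+2}$. It meets each of $c,c'$ once and is orthogonal to $\xi$ and $\eta$. Representing $\xi,\eta$ by curves disjoint from $c\cup w$ gives
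\[
T_wF_c(\xi,\eta)=F_c(\xi,\eta)+\pair{w,c}F_w(\xi,\eta).
\]
The same formula holds for $c'$, and subtracting gives $T_wv=v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $V$ be the representation, which we may assume is nontrivial. By Lemma \ref{lem:exist} and Section \ref{sec:sp}, it suffices to show that $\cI(S)$ acts trivially. As $\cI(S)$ is normal and $V$ is irreducible, it suffices to find a nonzero vector that it fixes. Let $u=\Phi(a_1,\dots,a_k)$ be a nonzero form with $k$ minimal, so that $1\le k\le g-3$.

Choose $\Sigma_{g,1}\subset S$ containing the handles $A_i$. By the Birman exact sequence, $\cI(S)$ is generated by $\cI(\Sigma_{g,1})$, boundary twists, and maps that push a boundary component around a loop. The loops can be chosen to meet $a_1\cup\dots\cup a_k$ at most once. These pushes and the boundary twists fix $u$ by Lemma \ref{lem:one}. By Theorem \ref{thm:CP}, it remains to consider $f\in\cI(\Sigma_J)$. If $J\not\subset\{1,\dots,k\}$, then $f$ moves at most two of $a_1,\dots,a_k$, and $fu=u$ by Lemmas \ref{lem:one} and \ref{lem:two}.

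Suppose that $J\subset\{1,\dots,k\}$. Let $s$ consist of the $a_i$ with $i\le k$ and $i\notin J$, and put $v=fu-u$. The surface $S\setminus s$ has genus $h=g-k+3\ge6$. Position its generators from Theorem \ref{thm:gen} so that $\Sigma_J$ is a regular neighborhood of $x_{2h-5}\cup\dots\cup x_{2h}$. Let $\Sigma\supset\Sigma_J$ be a regular neighborhood of the whole chain. The twists about the chain fix $v$ by Lemma \ref{lem:three}. The other generating curves miss $\Sigma_J$, so their twists commute with $f$ and fix $u$. Thus $\Mod(S\setminus s)$ fixes $v$. Since $f$ commutes with $\Gamma_i$ for $i\notin J$, the vector $v$ is a $(k-3)$-form. Hence $v=0$.
\end{proof}

\section{Temperley--Lieb representations}

Throughout this section, $R$ has genus $h\ge3$.

\begin{definition}
A nontrivial $\Mod(R)$-module is \emph{Temperley--Lieb}, with parameters $\alpha,\beta\in\C^\times$, if the operators $e_c=T_c-\alpha$ satisfy
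\[
e_a^2=(\beta-\alpha)e_a,\qquad e_ae_be_a=-\alpha\beta\,e_a
\]
for all curves $a,b$ meeting once.
\end{definition}

\begin{lemma}\label{lem:TLdim}
Let $V$ be Temperley--Lieb with $\alpha=\pm\beta$. Suppose that $e_{a_1}\cdots e_{a_{h-2}}\ne0$ for an $(h-2)$-system. If $h=16$ or $h\ge63$, then $\dim V\ge3^{h+1}$.
\end{lemma}
\begin{proof}
For a chain $x_1,\dots,x_{2h}$, the operators $u_i=e_{x_i}/\sqrt{-\alpha\beta}$ define an action of the Temperley--Lieb algebra $\TL_{2h+1}(\delta)$ with $\delta^2=2-\alpha/\beta-\beta/\alpha\in\{0,4\}$. For these values and an odd number of strands, the algebra is semisimple, and its simple modules are the standard modules \cite[Section 4]{RSA}. The standard module with $k$ cups, $0\le k\le h$, has dimension $d(h,k)$ and is killed by $u_1u_3\cdots u_{2j-1}$ when $j>k$. So $V$ contains one with $k\ge h-2$, and Lemma \ref{lem:num} applies.
\end{proof}

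\begin{proposition}\label{prop:short}
Let $V$ be a nontrivial irreducible $\Mod(R)$-module, and let $R'$ be the complement of a handle $A$. If $V$ has length at most $3$ over $\Mod(R')$, then $V$ is Temperley--Lieb.
\end{proposition}
\begin{proof}
Let $a,b\subset A$ meet once. The composition factors of $V$ over $\Gamma_A\times\Mod(R')$ have the form $W_i\otimes V_i$, with $\sum\dim W_i\le3$.

\smallskip\noindent\emph{Step 1: it suffices to find $\alpha\ne0$ such that $(T_a-\alpha)V$ is a simple $\Mod(R')$-module.}
Put $e_c=T_c-\alpha$. By Schur's lemma, $T_a$ and $e_ae_b$ act on $e_aV$ by scalars $\beta$ and $\gamma$. So $e_a^2=(\beta-\alpha)e_a$ and $e_ae_be_a=\gamma e_a$. By conjugation, these relations hold for all ordered pairs meeting once. Expanding the braid relation gives $(\alpha\beta+\gamma)(e_a-e_b)=0$. Hence $\gamma=-\alpha\beta$ by Lemma \ref{lem:inv}.

\smallskip\noindent\emph{Step 2: several factors.}
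In this case the top or the bottom factor has $\dim W_i=1$, with $T_a$ and $T_b$ acting by some $\alpha$. By Lemma \ref{lem:inv}, $e_a$ and $e_b$ are nonzero, and they have different images and different kernels. If the factor is at the top, then $e_aV$ and $e_bV$ are distinct $\Mod(R')$-submodules of equal dimension inside a module of length at most $2$. So they are simple. If it is at the bottom, then $\ker e_a$ and $\ker e_b$ are distinct, have equal dimension, and contain a common nonzero submodule. So they have length at least $2$, and again $e_aV$ is simple.

\smallskip\noindent\emph{Step 3: one factor.}
Now $V=W\otimes V'$, and $\dim W\ne1$ by Lemma \ref{lem:inv}. If $\dim W=2$, any eigenvalue $\alpha$ of $T_a$ will do. We show that $\dim W=3$ is impossible.

In that case the flips act by a scalar $s$. By \eqref{eq:scalar}, $T_c^4$ is the same for all nonseparating $c$, so it is a scalar $\kappa$. Put $X_c=(\kappa/s)T_c^2$. With $c=T_b^{-1}(a)$ we have $T_a^2T_b^2T_c^2=\phi=s$, so $X_aX_b=\epsilon X_bX_a$ with $\epsilon=s^2/\kappa^3$. Since $X_a^2$ is scalar, $\epsilon^2=1$. Taking determinants on $W$ gives $\epsilon^3=1$. So $\epsilon=1$, the $X$'s have square $1$, and $X_aX_b=X_c$.

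The group $K=\{1,X_a,X_b,X_c\}$ is normalized by $\Gamma_A$. It is nontrivial, since otherwise $\Gamma_A$ would act projectively through $S_3$, whose six elements cannot span the endomorphisms of $W$. So $K$ fixes no nonzero vector of $W$, and hence none of $V$. This gives $\dim V+3\tr X_a=0$.

Extend $a,b$ to a chain $a,b,a'$ with $(a,a')$ a system. The operators $X_a,X_b,X_{a'}$ commute, and $(1+X_a)(1+X_b)(1+X_{a'})=0$. Of the eight terms in this product, all but $1$ and $X_aX_{a'}$ have the form $X_x$ for a nonseparating curve $x$. Taking traces gives $\tr(X_aX_{a'})=\dim V$, so $X_a=X_{a'}$. Then $X_x$ is independent of $x$, and $X_c=X_aX_b=1$. This contradicts the nontriviality of $K$.
\end{proof}

\section{Unipotent representations}

Let $R$ have genus $h$, and fix $h$ disjoint handles, with groups $\Gamma_i\cong B_3$ and curves $a_i$ as before. A \emph{type} of a $\Mod(R)$-module $V$ is a tuple $(W^1,\dots,W^h)$ of simple $B_3$-modules whose tensor product is a composition factor of $V$ over $\prod\Gamma_i$. Mapping classes permute the handles, so the set of types is closed under permutations. Also,
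\begin{equation}\label{eq:types}
\dim V\ge\sum_{\text{types}}\ \prod_i\dim W^i .
\end{equation}
The \emph{width} $w(V)$ is the largest number of nontrivial entries in a type.

\begin{lemma}\label{lem:width}
If $w(V)\le k\le h-3$, then $N_{a_1}\cdots N_{a_{k+1}}V=0$. Consequently, an irreducible module of width at most $h-3$ is algebraic.
\end{lemma}
\begin{proof}
We induct on $k$. If $k=0$, then $\Gamma_1$ acts unipotently. A nilpotent group with cyclic abelianization is cyclic, so $T_{a_1}=T_{b_1}$, and $V$ is trivial by Lemma \ref{lem:inv}.

For $k>0$, lift idempotents to find an idempotent $\epsilon$ in the image of $\C[\Gamma_1]$ that acts as $0$ on the trivial composition factors and as $1$ on the others. Over the complement of the first handle, $\epsilon V$ has width at most $k-1$. By induction it is killed by $P=N_{a_2}\cdots N_{a_{k+1}}$. So $\epsilon PV=0$. This says that $PV$ has width $0$ over the complement of the handles $2,\dots,k+1$, a surface of genus at least $3$. The case $k=0$ gives $N_{a_1}PV=0$. The last assertion follows from Theorem \ref{thm:C}.
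\end{proof}

\begin{proposition}\label{prop:unip}
For $h\ge4$, let $u(h)$ be the least dimension of a unipotent $\Mod(\Sigma_{h,1})$-module of width at least $h-2$. Then $u(h)\ge2^h$, and $u(h)\ge3^h$ for $h\ge447$.
\end{proposition}
\begin{proof}
In a unipotent module, the nontrivial entries of a type have dimension at least $2$. So a module of width $w\ge h-2$ has dimension at least $2^w\binom hw\ge2^h$ by \eqref{eq:types}, as in \cite[Proposition 2.3]{KW}. We claim that for $h\ge64$,
\begin{equation}\label{eq:rec}
u(h)\ge\min\{3^h,\ 4u(h-1),\ 3^{17}u(h-16)\}.
\end{equation}
Granting this, induction gives $u(h)\ge3^h\min\{1,3^{(h-447)/16}\}$, which proves the proposition. The cases $h\le63$ of this bound follow from $u(h)\ge 2^h$ and $(3/2)^{63}<3^{24}$.

Let $M$ realize $u(h)$. Choose $\Sigma_{h-1,1}$ containing the handles $2,\dots,h$ and missing the first. Let $W_i\otimes M_i$ be the successive quotients in a composition series of $M$ over $\Gamma_1\times\Mod(\Sigma_{h-1,1})$. Call the index $i$ \emph{wide} if $w(M_i)\ge h-16$.

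\smallskip\noindent\emph{Case 1: some wide $i$ has $w(M_i)\le h-4$.}
Put $n=h-1$. By Lemma \ref{lem:width}, $M_i$ is an algebraic representation $V_\lambda$ of $\Sp(2n,\C)$. It has a weight with $w(M_i)$ nonzero coordinates, so $|\lambda|\ge w(M_i)$. It also has the weight $(1^m)$, where $m$ is the largest integer with $m\le\min\{|\lambda|,n\}$ and $m\equiv|\lambda|\pmod2$. So $m\le w(M_i)\le n-3$, which forces $|\lambda|=m=w(M_i)$. By Lemma \ref{lem:num}, $\dim M\ge3^h$.

\smallskip\noindent\emph{Case 2: every wide $i$ has $w(M_i)\ge h-3$, and $\sum_{i\text{ wide}}\dim W_i\ge4$.}
Then $\dim M\ge4u(h-1)$.

\smallskip\noindent\emph{Case 3: $\sum_{i\text{ wide}}\dim W_i\le3$.}
Choose disjoint subsurfaces $\Sigma_{16,1}$ and $\Sigma_{h-16,1}\subset\Sigma_{h-1,1}$ containing the first $16$ and the last $h-16$ handles. Some type of $M$ has at most two trivial entries, and we may place them among the first $16$. It occurs in a composition factor $Y\otimes M'$ of $M$ over $\Mod(\Sigma_{16,1})\times\Mod(\Sigma_{h-16,1})$. Thus $w(Y)\ge14$ and $w(M')=h-16$.

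Our composition series induces a filtration of $Y\otimes M'$. Each nonzero quotient contains $M'$, so it comes from a wide index $i$, and as a $\Gamma_1$-module it is a direct sum of copies of $W_i$. Not all of these $W_i$ are trivial. If one has dimension $3$, it is the only one, so the flip is scalar on $Y$. Then \eqref{eq:scalar} and unipotence give $T_a=T_{a'}$ for a $2$-system, contradicting Lemma \ref{lem:inv}.

So one $W_i$ has dimension $2$, and there is at most one other, which is trivial. A two-dimensional simple $B_3$-module with unipotent generators is $H_1(\Sigma_{1,1};\C)$, by the computation in Step 1 of Proposition \ref{prop:short}. The flip acts on it by $-1$, so the filtration splits over $\Gamma_1$. Hence $Y$ is a direct sum of copies of this module and the trivial module over each handle. It follows that $Y$ is Temperley--Lieb with $\alpha=\beta=1$, and that $N_{a_1}\cdots N_{a_{14}}Y\ne0$. By Lemma \ref{lem:TLdim}, $\dim M\ge\dim Y\cdot\dim M'\ge3^{17}u(h-16)$.
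\end{proof}

\section{Charged representations}

\begin{definition}
A nonzero $\Mod(R)$-module is \emph{charged} if the twist about some boundary component of $R$ acts by a scalar different from $1$.
\end{definition}

The point of this notion is that it survives cutting. If $V$ is charged and $s$ is a system, then every nonzero subquotient of $V$ over $\Mod(R\setminus s)$ is charged, and hence nontrivial.

Until Proposition \ref{prop:charged}, $V$ denotes a charged Temperley--Lieb module in genus $h\ge6$. Applying Lemma \ref{lem:inv}(1) one curve at a time gives two facts.
\begin{enumerate}
\item[(a)] The product $e_{a_1}\cdots e_{a_{h-2}}$ over an $(h-2)$-system is nonzero.
\item[(b)] If $\alpha\ne\beta$, so that nonseparating twists are diagonalizable, then every tuple in $\{\alpha,\beta\}^4$ occurs as the joint eigenvalues of the twists about a $4$-system.
\end{enumerate}

Let $a,b$ meet once and let $v\in e_aV$. The span of $v$ and $v'=e_bv$ is a quotient of the two-dimensional $B_3$-module $W_2$ defined by
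\[
T_av=\beta v,\quad T_av'=\alpha v'-\alpha\beta v,\quad T_bv=\alpha v+v',\quad T_bv'=\beta v'.
\]
On $W_2$, the operator $T_aT_b$ has trace $\alpha\beta$ and determinant $(\alpha\beta)^2$, so the flip is the scalar $-(\alpha\beta)^3$. For a chain $a,b,a'$ with boundary $y\cup y'$, equation \eqref{eq:chain} therefore gives
\begin{equation}\label{eq:zeta}
T_yT_{y'}=\zeta\,T_{a'}^2\quad\text{on }e_aV,\qquad\text{where }\zeta=\alpha^6\beta^4 .
\end{equation}

\begin{lemma}\label{lem:param}
If $\alpha\ne\pm\beta$, then $\alpha/\beta$ is a primitive cube root of unity, and one of the following holds:
\[
\text{\upshape(I)}\quad\beta=1\text{ and }\zeta=1,\qquad\qquad\text{\upshape(II)}\quad\beta\ne1\text{ and }\zeta\ne1 .
\]
\end{lemma}
\begin{proof}
Put $t=\alpha/\beta$. Call a subsurface of the interior of $R$ \emph{good} if its complement is connected. A good pair of pants with boundary $a,a',y$ is half of the neighborhood of a chain $a,b,a'$, and the other boundary curve $y'$ of this neighborhood is nonseparating. So \eqref{eq:zeta} gives the following rule:
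\begin{equation}\label{eq:rule}
\text{if $(T_a,T_{a'},T_y)$ has joint eigenvalues $(\beta,\mu,\nu)$, then $\nu\nu'=\zeta\mu^2$ for some $\nu'\in\{\alpha,\beta\}$.}
\end{equation}
By (b), both $\mu=\beta$ and $\mu=\alpha$ occur. Hence $\zeta\in\{1,t,t^2\}\cap\{1,t^{-1},t^{-2}\}$. As $t\ne\pm1$, there are three possibilities: $\zeta=1$; or $\zeta\ne1$ and $t^3=1$; or $\zeta=t^2=-1$. The second is (II), since there $\zeta=t^6\beta^{10}=\beta^{10}$.

For the other two, take a good four-holed sphere. Let $E\ne0$ be the subspace where three of its boundary twists act by $\beta$.

Suppose that $\zeta=t^2=-1$. Then \eqref{eq:rule} forces $\nu\ne\mu$. So on $E$ the three interior twists of the lantern relation act by $\alpha$, and the fourth boundary twist acts by $\beta$. Thus $\alpha^3=\beta^4$, that is, $\beta=t^3$. This gives $\alpha=1$ and $\zeta=t^{12}=1$, a contradiction.

Suppose that $\zeta=1$. Then \eqref{eq:rule} forces $\nu=\mu$, so all seven twists act on $E$ by $\beta$. Thus $\beta=1$ and $\alpha^6=1$. It remains to rule out that $\alpha$ has order $6$.

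Take a good five-holed sphere with boundary $c_1,\dots,c_4,w_4$, divided into pants $(c_1,c_2,w_2)$, $(w_2,c_3,w_3)$ and $(w_3,c_4,w_4)$. By (b), the twists about these curves have a joint eigenvector on which every $T_{c_i}$ acts by $\alpha$. Either $T_{w_3}$ acts by $\alpha$, or it acts by $\beta$, in which case $T_{w_2}$ and $T_{w_4}$ act by $\alpha$. Either way, there is a good four-holed sphere whose four boundary twists act by $\alpha$ on a nonzero subspace.

On this joint eigenspace the interior twists satisfy $T_xT_{x'}T_{x''}=\alpha^4$, and each is diagonalizable with eigenvalues in $\{1,\alpha\}$. The algebra they generate is generated by two idempotents, so it has a simple module of dimension $1$ or $2$. In dimension $1$ we get $\alpha^j=\alpha^4$ with $0\le j\le3$. In dimension $2$ none of the three twists is scalar, and determinants give $\alpha^3=\alpha^8$. Both are impossible if $\alpha$ has order $6$.
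\end{proof}

\begin{lemma}\label{lem:kindI}
Suppose that $V$ is of kind {\upshape(I)}.
\begin{enumerate}
\item If nonseparating curves $y,y'$ bound a copy of $\Sigma_{1,2}$, then $T_y=T_{y'}$ on $V$.
\item If nonseparating curves $a,a'$ bound a pair of pants with a boundary component $\partial$ of $R$, then $T_{a'}=T_\partial$ on $e_aV$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $a,b,a'$ be a chain with boundary $y\cup y'$. Let $Z$ be a joint eigenspace on which $T_y\ne T_{y'}$, so that $T_yT_{y'}=\alpha$ on $Z$. By \eqref{eq:zeta}, $T_{a'}^2=\alpha$ on $e_aZ$. The eigenvalues of $T_{a'}^2$ lie in $\{1,\alpha^2\}$, so $e_aZ=0$. Then $T_a,T_b,T_{a'}$ all act on $Z$ by $\alpha$, and the chain relation gives $T_yT_{y'}=\alpha^{12}=1$. Hence $Z=0$.

(2) Enlarge the pants to a four-holed sphere with boundary $a,\partial,c,w$ and connected complement. The interior curves of its lantern relation are $a'$, a curve $x$ enclosing $a$ and $c$, and a curve $x'$ enclosing $\partial$ and $c$. The pants $(a,c,x)$ and $(a,x',w)$ are good. On $e_aV$ we therefore have $T_x=T_c$ and $T_{x'}=T_w$ by \eqref{eq:rule}, and also $T_a=1$. The lantern relation reduces to $T_{a'}=T_\partial$.
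\end{proof}

In kinds (I) and (II), we have $\alpha^2-\alpha\beta+\beta^2\ne0$, so $W_2$ is simple. Every composition factor of $V$ over a handle is either $W_2$ or the one-dimensional module $W_1$ on which twists act by $\alpha$.

\begin{lemma}\label{lem:alltypes}
If $V$ is of kind {\upshape(I)} or {\upshape(II)}, then every element of $\{W_1,W_2\}^h$, except possibly $(W_1,\dots,W_1)$, is a type of $V$. In particular $\dim V\ge3^h-1$, and the $\alpha$-eigenspace of a nonseparating twist has dimension at least $2\cdot3^{h-1}-1$.
\end{lemma}
\begin{proof}
Let $P$ be a genus one subsurface containing the $j$th handle. Call a $\Mod(P)$-subquotient $Z\ne0$ of $V$ \emph{pure} if only one of $W_1,W_2$ occurs in it over $\Gamma_j$. If only $W_1$ occurs, then $e_{a_j}Z=0$. If only $W_2$ occurs, then $e_{a_j}Z$ generates $Z$ over $\Gamma_j$. In both cases the flip is a scalar $s$ on $Z$, with $s^2=\alpha^{12}$. Cubes of nonseparating twists are scalar, so \eqref{eq:scalar} gives
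\begin{equation}\label{eq:pure}
T_a=T_{a'}\quad\text{and}\quad T_yT_{y'}=\alpha^{12}\qquad\text{on }Z
\end{equation}
for every chain $a,b,a'$ in $P$ with boundary $y\cup y'$. If $P$ misses the other handles and there are no pure subquotients, then the $j$th entry of a type can be changed at will.

\smallskip\noindent\emph{Kind (I).}
Let $\partial$ be a boundary component whose twist acts by $\mu\ne1$. By Lemma \ref{lem:kindI}(2), $\mu=\alpha$. Choose $P\cong\Sigma_{1,2}$, missing the other handles, with boundary $\partial\cup\gamma$. Let $\delta$ be the boundary of the $j$th handle. Enlarge the pants $(\delta,\partial,\gamma)$ to a four-holed sphere with boundary $\delta,\partial,y_1,y_2$, where the $y_i$ are nonseparating. Its interior curves are $\gamma$ and two curves $y_1',y_2'$, where $y_i\cup y_i'$ bounds a copy of $\Sigma_{1,2}$. By Lemma \ref{lem:kindI}(1), the lantern relation reduces to $T_\gamma=T_\delta T_\partial$. On a pure subquotient, $T_\delta=s^2=1$, so \eqref{eq:pure} gives $\alpha^2=T_\partial T_\gamma=1$. This is false, so all $2^h$ types occur.

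\smallskip\noindent\emph{Kind (II).}
The types of $e_{a_1}V\ne0$ over the handles $2,\dots,h$ correspond to the types of $V$ with first entry $W_2$. For $j\ge2$, take a copy of $\Sigma_{2,1}$ that contains the handles $1$ and $j$ and misses the others. Let $P$ be obtained by cutting it along $a_1$. Choose a chain $a_1,b,a_j$ in this $\Sigma_{2,1}$, with boundary $y\cup y'$. Then $y,a_j,y'$ lie in $P$, and some curve of $P$ meets each of them once. On a pure subquotient of $e_{a_1}V$, \eqref{eq:pure} gives $T_y=T_{a_j}=T_{y'}$, and then \eqref{eq:zeta} gives $\zeta=1$. This is false, so all types with first entry $W_2$ occur. Now permute the handles.

\smallskip
The dimension bounds follow from \eqref{eq:types} and its analogue for eigenspaces, since $\alpha$ has multiplicity $2$ in $W_1\oplus W_2$.
\end{proof}

\begin{proposition}\label{prop:charged}
A charged module in genus $h\ge300$ has dimension at least $3^h-1$. If $h\ge301$, an irreducible charged module of dimension less than $4(3^{h-1}-1)$ is Temperley--Lieb of kind {\upshape(I)} or {\upshape(II)}.
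\end{proposition}
\begin{proof}
Let $p(h)$ be the least dimension of a charged module, over all surfaces of genus $h$. Let $V$ be irreducible and charged, with $h\ge63$. Its composition factors over the complement of a handle are charged. So either $\dim V\ge4p(h-1)$, or $V$ is Temperley--Lieb by Proposition \ref{prop:short}. In the latter case, if $\alpha=\pm\beta$, then $\dim V\ge3^{h+1}$ by (a) and Lemma \ref{lem:TLdim}. Otherwise $V$ is of kind (I) or (II), and $\dim V\ge3^h-1$ by Lemma \ref{lem:alltypes}.

Thus $p(h)\ge\min\{3^h-1,4p(h-1)\}$ for $h\ge63$. By induction, $p(h)\ge\min\{3^h-1,4^{h-62}\}$. Since $(4/3)^{300}>4^{62}$, this proves the first assertion. The second follows from the same case division.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $g=3$ this is Theorem \ref{thm:kor}. For $g\ge4$, the representation is unipotent by Lemma \ref{lem:KW}. Restricting to $\Sigma_{g,1}\subset S$ and applying Proposition \ref{prop:unip} shows that its width is at most $g-3$. So it is algebraic by Lemma \ref{lem:width}.
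\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $V$ be irreducible with $\dim V<5(3^{g-2}-1)$. If $V$ is unipotent, then it is algebraic by Proposition \ref{prop:unip} and Lemma \ref{lem:width}. Assume that it is not. For a nonseparating curve $a$, write $V=U_a\oplus Y_a$, where $U_a$ is the generalized $1$-eigenspace of $T_a$ and $Y_a\ne0$ is the sum of the other generalized eigenspaces.

\smallskip\noindent\emph{Step 1: $Y_a$ is Temperley--Lieb of kind {\upshape(I)} over $\Mod(S\setminus a)$.}
Every composition factor of $Y_a$ is charged. By Proposition \ref{prop:charged}, two of them would give $\dim V\ge2(3^{g-1}-1)$, which is too large. So $Y_a$ is irreducible, and $T_a$ acts on it by a scalar $\mu\ne1$. By Lemma \ref{lem:inv}(1), $U_a\ne0$.

Let $(a,a')$ be a system. If $U_a\cap Y_{a'}=0$, then $U_a=U_{a'}$, contradicting Lemma \ref{lem:inv}(2). So $U_a\cap Y_{a'}$ is a charged module in genus $g-2$, and has dimension at least $3^{g-2}-1$. Hence $\dim Y_a<4(3^{g-2}-1)$, and $Y_a$ is of kind (I) or (II) by Proposition \ref{prop:charged}.

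In kind (II), we have $\{\alpha,\beta\}=\{1,\mu\}$ and $\beta\ne1$, so $\alpha=1$. Then Lemma \ref{lem:alltypes}, applied to $Y_a$ and $Y_{a'}$, gives
\[
\dim V\ge\dim Y_a+\dim(U_a\cap Y_{a'})\ge(3^{g-1}-1)+(2\cdot3^{g-2}-1),
\]
which is too large.

\smallskip\noindent\emph{Step 2: no nonzero $\Gamma_A$-submodule of $V$ is unipotent.}
For a handle $A$, let $F(A)$ be the largest unipotent $\Gamma_A$-submodule of $V$. It is preserved by all twists about curves disjoint from $A$. Let $A'$ be a handle disjoint from $A$, and let $a'\subset A'$ be nonseparating. The composition factors of $Y_{a'}$ over $\Gamma_A$ are $W_1$ and $W_2$, and neither is unipotent. So $F(A)\cap Y_{a'}=0$, and therefore $F(A)\subset F(A')$. By symmetry the two are equal. Take $A$ and $A'$ at opposite ends of the chain in Theorem \ref{thm:gen}. Every generating curve misses one of them, so $F(A)$ is a $\Mod(S)$-submodule. It is not all of $V$, so it is zero.

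\smallskip\noindent\emph{Step 3: relations on $Y_a$ hold on $V$.}
Let $a\subset A$ be nonseparating, and let $X\in\C[\Mod(S\setminus A)]$ vanish on $Y_a$. Then $XV$ is a $\Gamma_A$-submodule of $U_a$, so $XV=0$ by Step 2.

We apply this to three elements. The first is $T_c^3-1$, for $c$ nonseparating. The second is $T_y-T_{y'}$, for $y,y'$ as in Lemma \ref{lem:kindI}(1). The third is $T_c-T_{c'}$, where $c,c'$ are nonseparating and bound a pair of pants with a boundary component $\partial$ of $S$. To see that the third vanishes on $Y_a$, note that $V$ is too small to be charged, so $T_\partial=1$. By Lemma \ref{lem:kindI}(2), $T_c$ and $T_{c'}$ have the same $1$-eigenspace on $Y_a$. They commute and are diagonalizable with eigenvalues $1$ and $\alpha$, so they agree there.

By the Birman exact sequence and Johnson's theorem, the boundary twists and the elements $T_cT_{c'}^{-1}$ and $T_yT_{y'}^{-1}$ normally generate $\cI(S)$. So $V$ factors through $\Sp(2g,\Z)$, and cubes of transvections act trivially. By Section \ref{sec:sp}, $V$ factors through $\Sp(2g,\F_3)$ and is a Weil representation.

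Finally, the Weil representations are nontrivial and have finite image, so they are not algebraic. Their dimensions are less than $5(3^{g-2}-1)$. This gives the last assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Apply Theorems \ref{thm:A} and \ref{thm:B} to the composition factors of $V$. In (1), $\cI(S)$ acts trivially on each of them, so its image is unipotent and hence nilpotent. Since $\cI(S)$ contains a nonabelian free group, $V$ is not faithful. In (2), every factor is algebraic. A unitary representation is semisimple, and its unipotent elements are trivial, so the nonseparating twists act trivially on it.
\end{proof}

\end{document}
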